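# A global solution of the second mixed projection problem for almost all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi_iK$ be the projection body of order $i$ of a convex body $K\subset\mathbb R^n$. The second mixed projection problem asks whether, for $2\le i\le n-2$, only balls are homothetic to $\Pi_i^2K$. This was known only in a small $C^2$-neighbourhood of the ball. We prove it for all convex bodies when $i\le n/4$ and, in large dimensions, when $i\le n-n^{3/4+\varepsilon}$. In the same ranges, the normalized iterates $\Pi_i^kK$ of every convex body converge to the ball.

## 1. Introduction

A convex body is a compact convex set with non-empty interior. For $1\le i\le n-1$, the projection body of order $i$ is defined by
$$h_{\Pi_iK}(x)=V_i(K|x^\perp),\qquad x\in S:=S^{n-1},$$
where $h$ denotes the support function and $V_i$ the $i$th intrinsic volume. Put $\mathcal P_i(K)=V_{i+1}(\Pi_iK)/V_{i+1}(K)^i$. The class reduction of Schneider and Lutwak ([7]; see [14, Proposition 1.1]) states that
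$$\mathcal P_i(\Pi_iK)\le \mathcal P_i(K),\quad\text{with equality if and only if $\Pi_i^2K$ is homothetic to $K$.}\tag{1.1}$$
This led to the problem of finding all bodies $K$ homothetic to $\Pi_i^2K$; see [5, Problems 4.5, 4.6] and [8]. We call such bodies *solutions*.

**Previous results.**

- For $i=1$, the solutions are the balls (Schneider [17]).
- For $i=n-1$, there are many solutions, and Weil [19] classified the polytopal ones. Ivaki [6b] and Saroglou–Zvavitch [16] proved that solutions close to the ball are ellipsoids.
- For $2\le i\le n-2$, Ivaki [6a] proved that solutions in a $C^2$-neighbourhood of the ball are balls. Local uniqueness and local convergence of iterates were extended to classes of Minkowski valuations in [14, 13, 2].
- Proofs of Petty's conjecture on the minimum of $\mathcal P_{n-1}$ appeared in 2026, for $n=3$ in [3] and for $n\ge4$ in [12]. By [7], they imply that balls minimize every $\mathcal P_i$. This does not classify solutions, which need not be minimizers: for $i=n-1$ the cube is one. We do not use these results.

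The analogous global problem for the intersection body operator was solved in [11] by continuous Steiner symmetrization. To my knowledge, the solutions for $\Pi_i$ had not been determined for any pair $(n,i)$ with $2\le i\le n-2$.

**Theorem 1.** *For every $\varepsilon>0$ there is $n_0(\varepsilon)$ with the following property. Let $i\ge2$, and suppose that*

*(a) $n\ge 4i$, or*

*(b) $n\ge n_0(\varepsilon)$ and $i\le n-n^{3/4+\varepsilon}$.*

*If $K\subset\mathbb R^n$ is a convex body and $\Pi_i^2K$ is homothetic to $K$, then $K$ is a ball.*

**Theorem 2.** *Let $(n,i)$ be as in Theorem 1. For every convex body $K\subset \mathbb R^n$, the bodies $\Pi_i^kK$, dilated to have mean width $2$, converge to the unit ball in the Hausdorff metric. In particular, if $\Pi_i^kK$ is homothetic to $K$ for some $k\ge1$, then $K$ is a ball.*

No smoothness, symmetry or closeness to the ball is assumed. The theorems cover a proportion of the orders that tends to $1$ as $n\to\infty$. They do not settle the remaining pairs $(n,i)$, which include $i=n-1$, and I have not computed $n_0(\varepsilon)$.

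**Method.** In Section 2 we rewrite the equation in terms of the random projection onto the orthogonal complement of $i$ volume-sampled vectors. In Section 3 we prove a contraction inequality for the traceless curvature, which gives (a) and an explicit pinching criterion. In Section 4 we show that under (b) every solution satisfies this criterion. That step combines an exact matrix identity with the spectral gap theorem of Anari, Liu, Oveis Gharan and Vinzant [1]. Its bootstrap and notation are modelled on isotropic local laws for random matrices [4].

## 2. Volume sampling

Throughout,
$$d=n-i,\qquad r=d-1,\qquad m=n-1 .$$
We may assume $d\ge6$. All projections are orthogonal, and $\|N\|$ is the operator norm. We write $[x_1,\dots,x_k]$ for the $k$-volume of the parallelepiped spanned by $x_1,\dots,x_k$.

Let $\mu$ be a probability measure on $S$ whose support spans $\mathbb R^n$. A *$k$-sample* from $\mu$ is a random tuple $(X_1,\dots,X_k)$ with density proportional to $[x_1,\dots,x_k]$ with respect to $\mu^{\otimes k}$. For an $i$-sample, let $R$ be the projection onto $\{X_1,\dots,X_i\}^\perp$; it has rank $d$. Let $R_+$ be the corresponding projection for an $(i+1)$-sample, and put
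$$\Sigma=\mathbb ER,\qquad \Sigma_+=\mathbb ER_+ .$$
Let $\mathcal T\mu$ be the law of a uniformly distributed unit vector in the range of $R$.

Let $Z_\mu$ be the zonoid with support function $\int|u\cdot x|\,d\mu(x)$. The formula for intrinsic volumes of zonoids [18, §5.3] gives
$$V_i(Z_\mu|x^\perp)=\frac{2^i}{i!}\int[x_1,\dots,x_i,x]\,d\mu^{\otimes i}=V_i(Z_\mu)\,\mathbb E|Rx| .$$
If $u$ is uniform on the unit sphere of the range of $R$, then
$$\mathbb E_u|x\cdot u|=c_d|Rx|,\qquad \mathbb E_u[\operatorname{sgn}(x\cdot u)u]=c_d\frac{Rx}{|Rx|},\tag{2.1}$$
where the last expression is read as $0$ if $Rx=0$. Thus $\Pi_iZ_\mu$ is a dilate of $Z_{\mathcal T\mu}$.

The support function of any $\Pi_iM$ is a multiple of the cosine transform of the area measure $S_i(M,\cdot)$. Hence every solution is a zonoid. After a homothety it is $K=Z_\mu$ with $\mu$ an even probability measure. Put $\mu'=\mathcal T\mu$ and $K'=Z_{\mu'}$. Even generating measures are unique, so
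$$\mathcal T\mu=\mu',\qquad \mathcal T\mu'=\mu .$$
We fix such a pair until the end of Section 4. Primed objects are defined from $\mu'$, and the two samples are independent. Every statement has a counterpart with primed and unprimed objects exchanged. Note that $h_{K'}(x)=c_d\,\mathbb E|Rx|$.

Let $G$ be the image under $R'$ of an independent standard Gaussian vector. Then $G/|G|$ has law $\mu$, and $|G|$ is independent of $(R,R',G/|G|)$.

**Lemma 3.** *We have $\Sigma_+=\Sigma_+'$. For every unit vector $\theta$,*
$$\Sigma_+\theta\cdot\theta=\frac1{\mathbb E|RG|}\,\mathbb E\Big[|RG|\,|R\theta|^2-\frac{(G\cdot R\theta)^2}{|RG|}\Big],\tag{2.2}$$
$$1-\Sigma_+\theta\cdot\theta=\frac{i+1}{\mathbb E|RG|}\,\mathbb E\,\frac{(G\cdot\theta)(G\cdot R\theta)}{|RG|}.\tag{2.3}$$

*Proof.* Take an $i$-sample and an independent $x\sim\mu$, and reweight by $|Rx|/\mathbb E|Rx|$. The result is an $(i+1)$-sample, with $R_+=R-Rx\otimes Rx/|Rx|^2$. This gives (2.2).

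Also $I-R_+=\sum_jX_j\otimes X_j^*$, where $(X_j^*)$ is the dual basis in the span of the sample. The vector dual to $x$ is $Rx/|Rx|^2$. By exchangeability and (2.1),
$$I-\Sigma_+=(i+1)\frac{\mathbb E[x\otimes Rx/|Rx|]}{\mathbb E|Rx|}
=(i+1)\frac{\iint \operatorname{sgn}(x\cdot u)\,x\otimes u\,d\mu(x)\,d\mu'(u)}{\iint|x\cdot u|\,d\mu(x)\,d\mu'(u)} .$$
The first equality gives (2.3). Exchanging $\mu$ and $\mu'$ transposes the last matrix. That matrix is symmetric, so $\Sigma_+=\Sigma_+'$. ∎

Let $R_1$ be the projection onto $\{X_2,\dots,X_i\}^\perp$. Then
$$R_1=R+Y\otimes Y,\qquad Y=R_1X_1/|R_1X_1| .$$

**Lemma 4.** *For every symmetric matrix $N$ and $p=2,4,8,\dots$,*
$$\|\operatorname{tr}N(R-\Sigma)\|_{L^p}\le C_p\sqrt n\,\|NY\cdot Y\|_{L^p},\tag{2.4}$$
$$|\operatorname{tr}N(\Sigma-\Sigma_+)|\le2\sqrt n\,\|N\|,\tag{2.5}$$
*where $C_p$ depends only on $p$.*

*Proof.* We use [1, Theorem 1.1 and Corollary 1.8]. Let $L$ be a positive semidefinite matrix, and give each $k$-element index set $J$ probability proportional to $\det(L_J)^{1/2}$. Consider the chain that deletes a uniformly chosen element and resamples it conditionally on the others. The cited result says that this chain has spectral gap at least $1/k$.

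For a $k$-sample from a finitely supported measure, in any dimension, this gives
$$\operatorname{Var}F\le k\,\mathbb E\operatorname{Var}(F\mid X_2,\dots,X_k)\le k\,\mathbb E(F-F_1)^2\tag{2.6}$$
whenever $F$ is symmetric and $F_1$ depends only on $X_2,\dots,X_k$. If $F$ and $F_1$ are bounded and continuous on linearly independent tuples, the outer inequality extends to all measures by weak approximation. Indeed, multiplication by $[x_1,\dots,x_k]$ makes all the integrands continuous everywhere.

Put $\xi=\operatorname{tr}N(R-\Sigma)$ and $\Delta=NY\cdot Y$. Apply (2.6) with $F=\xi^p$ and $F_1=(\xi+\Delta)^p$. For $p=1$ this gives (2.4) in $L^2$. In general, Hölder's inequality gives
$$\|\xi\|_{2p}^{2p}\le\|\xi\|_p^{2p}+np^2\|\Delta\|_{2p}^2\big(\|\xi\|_{2p}+\|\Delta\|_{2p}\big)^{2p-2}.$$
We may assume $\Delta\not\equiv0$. If (2.4) holds for $p$, then $y=\|\xi\|_{2p}/(\sqrt n\|\Delta\|_{2p})$ satisfies $y^{2p}\le C_p^{2p}+p^2(y+1)^{2p-2}$. This proves (2.4) for $2p$.

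For (2.5), take an $(i+1)$-sample from $(1-s)\mu+s\delta_{e_{n+1}}$ in $\mathbb R^{n+1}$. Choose $s$ so that $e_{n+1}$ occurs with probability $1/2$. If it occurs, the other vectors form an $i$-sample from $\mu$. Otherwise we have an $(i+1)$-sample from $\mu$. Extend $N$ by zero, and let $F$ be its trace against the projection onto the complement of the sample. Deleting one vector changes $F$ by at most $\|N\|$. Hence
$$\tfrac14\big(\operatorname{tr}N(\Sigma-\Sigma_+)\big)^2\le\operatorname{Var}F\le n\|N\|^2 .\qquad∎$$

The next two lemmas will give regularity. Let $Q$ range over projections of rank at least $r$, let $\nu$ range over $\{\mu,\mu'\}$, and define
$$w=\inf_{Q,\nu}\int|Qy|\,d\nu,\qquad M(t)=\sup_{Q,\nu}\int\frac{d\nu(y)}{\max(t,|Qy|)},\qquad M_*=\sup_{Q,\nu}\int|Qy|^{-3/2}d\nu .$$
Note that $w>0$ and $M(t)\le1/t$.

**Lemma 5.** *For $x\in S$, $0<t\le1$, and $Q,\nu$ as above,*
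$$\mathbb E|Rx|^{-3/2}\le n^{5/2}M_*/w,\tag{2.7}$$
$$\nu\{y:|Qy|\le t\}\le 2n^5\,\big(tM(t)/w\big)^2 .\tag{2.8}$$

*Proof.* Let $F$ be a subspace of dimension $k\in\{1,2\}$, and let $\Phi=P_{F^\perp}+tP_F$. Write $[X]=[X_1,\dots,X_i]$. Let $c_l^2$ be the eigenvalues of $P_FR|_F$. Sylvester's determinant identity gives
$$D_t:=\frac{[\Phi X]}{[X]}=\prod_{l=1}^k\big(t^2+(1-t^2)c_l^2\big)^{1/2}.$$

Expand $X_1\wedge\dots\wedge X_i$ using $X_j=P_{F^\perp}X_j+P_FX_j$. A nonzero term has at most $k$ factors in $F$, so there are at most $n^k$ such terms. All factors have norm at most $1$, and $P_{F^\perp}=P_{F^\perp}\Phi$. Therefore
$$[X]\le n^k\,[\Phi X_j:j\notin J]$$
for at least one $k$-element set $J$.

Suppose $J=\{i-k+1,\dots,i\}$. Put $E_j=\operatorname{span}(X_1,\dots,X_j)$ and
$$a_j=\operatorname{dist}(X_j,E_{j-1})\le1,\qquad b_j=\operatorname{dist}(X_j,E_{j-1}+F).$$
Since $\operatorname{dist}(\Phi X_j,\Phi E_{j-1})\ge\max(ta_j,b_j)$, for $p>0$ we get
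$$[X]\,D_t^{-p}\le n^{kp}\,[X_1,\dots,X_{i-k}]\prod_{j\in J}\frac{a_j}{\max(ta_j,b_j)^p}.$$
Each factor in the product is at most $b_j^{-p}$. For $p=1$ it is also at most $1/\max(t,b_j)$. Moreover $b_j=|Q_jX_j|$, where $Q_j$ has rank at least $r$ and depends only on the earlier vectors.

Integrate successively in $X_i,\dots,X_{i-k+1}$, and sum over the at most $n^k$ sets $J$, using symmetry. We also have $\int[X]\,d\mu^{\otimes i}\ge w^k\int[X_1,\dots,X_{i-k}]\,d\mu^{\otimes(i-k)}$. It follows that
$$\mathbb ED_t^{-3/2}\le n^{5/2}M_*/w\quad(k=1),\qquad \mathbb ED_t^{-1}\le n^4(M(t)/w)^2\quad(k=2).$$
Taking $F=\mathbb Rx$ and $t\downarrow0$ proves (2.7).

For (2.8), take a plane $F$ in the range of $Q$, and let $u$ be uniform on the unit sphere of the range of $R$. In suitable orthonormal coordinates on that range,
$$|Qu|^2\ge|P_Fu|^2=c_1^2u_1^2+c_2^2u_2^2.$$
The density of $(u_1,u_2)$ is at most $d/(2\pi)$. Hence
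$$\mathbb P(|Qu|\le t\mid R)\le\frac{2d}{\pi}\,\frac{t^2}{\max(t,c_1)\max(t,c_2)}\le\frac{2nt^2}{D_t}.$$
Taking expectations proves (2.8) for $\mu'$. The case of $\mu$ is symmetric. ∎

**Lemma 6.** *If $M_*<\infty$, then $h_K$ and $h_{K'}$ are $C^2$ away from the origin, and*
$$D^2h_{K'}(x)=c_d\,\mathbb E\Big[\frac{R}{|Rx|}-\frac{Rx\otimes Rx}{|Rx|^3}\Big].\tag{2.9}$$

*Proof.* For $s>0$, the function $\mathbb E(|Rx|^2+s)^{1/2}$ is smooth. The Hessian of its integrand has norm at most $|Rx|^{-1}$. As $s\downarrow0$, this Hessian converges to the integrand of (2.9), uniformly on $\{|Rx|\ge a\}$ for each $a>0$. The event $\{|Rx|<a\}$ contributes at most $a^{1/2}\,\mathbb E|Rx|^{-3/2}$. By (2.7), the Hessians therefore converge locally uniformly on $\mathbb R^n\setminus\{0\}$. ∎

## 3. A contraction inequality

Suppose that $h_K$ and $h_{K'}$ are $C^2$. Put
$$A(u)=D^2h_K(u)|_{u^\perp},\qquad A'(x)=D^2h_{K'}(x)|_{x^\perp},\qquad f=\sigma_i(A),\qquad f'=\sigma_i(A'),$$
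where $\sigma_j$ is the $j$th elementary symmetric function of the eigenvalues. The measure $S_i(K,\cdot)$, and hence $\mu'$, has density proportional to $f$. The formula for the Hessian of a cosine transform [10] gives
$$A'(x)=c\int_{S\cap x^\perp}u\otimes u\,f(u)\,du\tag{3.1}$$
with $c>0$, and symmetrically for $A$. In Propositions 7 and 8 we assume that $A$ and $A'$ are positive definite.

**Newton tensors.** Let $C$ be a positive definite operator on a space of dimension $k>i$, with eigenvalues $\lambda_1,\dots,\lambda_k$. Let $T(C)$ be the gradient of $\sigma_{i+1}$ at $C$. Its eigenvalues are $\sigma_i(\lambda|a)$, where the bar indicates omitted variables. If $C_v$ denotes the compression of $C$ to $v^\perp$, then
$$\operatorname{tr}T(C)=(k-i)\sigma_i(C),\qquad T(C)v\cdot v=\sigma_i(C_v)\quad(|v|=1).$$
On a unit sphere, $C=\nabla^2h+hI$ is a Codazzi tensor, so $T(C)$ is divergence free [15]. Thus
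$$\int\operatorname{tr}\big(T(C)\nabla^2\varphi\big)=0\tag{3.2}$$
for all smooth $\varphi$. By approximation, this holds for $h\in C^2$.

Extend operators on subspaces by zero, and write $\langle P,Q\rangle=\frac1m\operatorname{tr}PQ$ and $|P|^2=\langle P,P\rangle$. Define the traceless operators
$$\widehat C=\frac{kC}{\operatorname{tr}C}-I,\qquad H(C)=\frac{kT(C)}{\operatorname{tr}T(C)}-I .$$
We have $\sigma_i(\lambda|a)-\sigma_i(\lambda|b)=(\lambda_b-\lambda_a)\sigma_{i-1}(\lambda|ab)$. Also $\sum_az_a^2=\frac1k\sum_{a<b}(z_a-z_b)^2$ whenever $\sum_az_a=0$. Hence
$$|H(C)|\le\gamma(C)\,|\widehat C|,\qquad \gamma(C):=\max_{a\ne b}\frac{\sigma_1(\lambda)\,\sigma_{i-1}(\lambda|ab)}{(k-i)\,\sigma_i(\lambda)} .\tag{3.3}$$
Compression does not increase the distance to the scalar operators. So, for a unit vector $x\perp u$ and $A=A(u)$,
$$\frac{\operatorname{tr}A_x}{m-1}\,|\widehat{A_x}|\le\frac{\operatorname{tr}A}{m}\,|\widehat A| .\tag{3.4}$$

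**Two identities.** Let $(x,u)$ be a random orthonormal pair with density proportional to $f(u)f'(x)$ with respect to the rotation invariant measure. By (3.1),
$$\mathbb E[u\otimes u\mid x]=A'/\operatorname{tr}A' .\tag{3.5}$$
Let $I_0$ be the projection onto $\{x,u\}^\perp$, and put
$$H_0=H(A_x),\qquad \rho=1+H(A)x\cdot x=\frac{m\,\sigma_i(A_x)}{r\,\sigma_i(A)} .$$
Then $T(A_x)$ is a constant multiple of $f\rho\,(I_0+H_0)$.

Fix $x$ and a traceless symmetric operator $N$ on $x^\perp$. On the sphere $S\cap x^\perp$, the function $q(u)=Nu\cdot u$ satisfies $\nabla q=2I_0Nu$ and $\nabla^2q=2(I_0NI_0-qI_0)$. Therefore
$$\operatorname{tr}\big((I_0+H_0)\nabla^2q\big)=2m\big(\langle H_0,N\rangle-q\big).$$
Apply (3.2) on this sphere to the restriction of $h_K$, for which $C=A_x$. The choices $\varphi=q$ and $\varphi=q^2/2$ give
$$\mathbb E[\rho q\mid x]=\mathbb E[\rho\langle H_0,N\rangle\mid x],\tag{3.6}$$
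$$\mathbb E[\rho q^2\mid x]=\mathbb E\Big[\rho q\langle H_0,N\rangle+\frac{2\rho}m(I_0+H_0)Nu\cdot Nu\ \Big|\ x\Big].\tag{3.7}$$

**Proposition 7.** *Suppose that*
$$|H(A)|\le\gamma_1|\widehat A|,\qquad \rho|H_0|\le\gamma_2|\widehat A|,\qquad \mathbb E[(Nu\cdot u)^2\mid x]\le\gamma_3|N|^2$$
*for all $x,u,N$ as above, and that the same bounds hold with $K$ and $K'$ exchanged. If $\gamma_1\gamma_3+\gamma_2<1$, then $K$ is a ball.*

*Proof.* Let $a^2=\mathbb E|\widehat A|^2$ and $b^2=\mathbb E|\widehat{A'}|^2$. Take $N=\widehat{A'}(x)$. By (3.5), $\mathbb E[q\mid x]=|\widehat{A'}|^2$. So (3.6) gives
$$b^2=-\mathbb E[(\rho-1)q]+\mathbb E[\rho\langle H_0,\widehat{A'}\rangle].$$
Conditioning on $u$ gives $\mathbb E(\rho-1)^2\le\gamma_3\gamma_1^2a^2$, and conditioning on $x$ gives $\mathbb Eq^2\le\gamma_3b^2$. Thus $b^2\le(\gamma_1\gamma_3+\gamma_2)ab$. The same bound holds for $a^2$, so $a=b=0$.

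Hence $A$ is everywhere scalar, and $T(A)=\frac rm fI$. By (3.2) on $S$, the function $f$ is weakly harmonic, hence constant. So $K'$ is a ball, and therefore so is $K$. ∎

**Proposition 8.** *Let $d\ge14$ and $\kappa=1+d/(16n)$. Suppose that, at every point, the ratio of any two eigenvalues of $A$ is at most $\kappa$, and likewise for $A'$. Then $K$ is a ball.*

*Proof.* Let $C$ have eigenvalue ratios at most $\kappa$. Replacing one variable of an elementary symmetric function by another eigenvalue changes its value by a factor of at most $\kappa$. So the eigenvalues of $I+H(C)$ lie in $[\kappa^{-1},\kappa]$, and the numbers $\sigma_{i-1}(\lambda|ab)$ differ by factors of at most $\kappa^2$. Furthermore,
$$\sum_{a\ne b}\lambda_a\sigma_{i-1}(\lambda|ab)=i(k-i)\sigma_i,\qquad\sum_{a\ne b}\lambda_a=(k-1)\sigma_1 .$$
It follows that $\gamma(C)\le\kappa^2i/(k-1)$.

Apply this to $A$ and $A_x$. We obtain $\kappa^{-1}\le\rho\le\kappa$ and $|H_0|\le\kappa-1$. By (3.3) and (3.4), we may take
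$$\gamma_1=\kappa^2,\qquad\gamma_2=\kappa^4\,i/(m-2).$$
In (3.7), use $q\langle H_0,N\rangle\le\frac12q^2+\frac12(\kappa-1)^2|N|^2$. By (3.5), we also have $\mathbb E[|Nu|^2\mid x]\le\kappa|N|^2$. This shows that we may take
$$\gamma_3=\kappa^2\big((\kappa-1)^2+4\kappa^2/m\big).$$
With $\beta=d/n$, and using $d\ge14$, we get
$$\gamma_1\gamma_3+\gamma_2\le\kappa^6\Big(\frac{i+4}{n-3}+(\kappa-1)^2\Big)\le e^{3\beta/8}\Big(1-\frac\beta2+\frac\beta{256}\Big)<1.\qquad∎$$

### Proof of Theorem 1(a)

Here $r\ge3i-1$. A subspace of dimension at least $r$ meets every $d$-dimensional subspace in dimension at least $n-2i-1\ge3$. Both $\mu$ and $\mu'$ are mixtures of uniform measures on unit spheres of $d$-dimensional subspaces. Hence $M_*<\infty$, and Lemma 6 applies.

The integrand of (2.9) is a positive multiple of a projection of rank $r\ge i$. So $f,f'>0$, and by (3.1) the operators $A,A'$ are positive definite.

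We claim that the law of $u$ given $x$ is a mixture of uniform measures on unit spheres of $r$-dimensional subspaces of $x^\perp$. To see this, restrict $\mu'=\mathcal T\mu$ to $\{|u\cdot x|<s\}$, divide by $s$, and let $s\downarrow0$. For fixed $R$, the limit is the uniform measure on $S\cap x^\perp\cap\operatorname{ran}R$ with mass proportional to $|Rx|^{-1}$. A multiple of $|Rx|^{-1}$ also bounds the masses before the limit. The claim follows by dominated convergence and (2.7).

Let $N$ be traceless on $x^\perp$. Suppose its compression to an $r$-dimensional subspace has trace $s$ and traceless part $N_0$. For $u$ uniform on the unit sphere of that subspace,
$$\mathbb E(Nu\cdot u)^2=\frac{s^2}{r^2}+\frac{2\operatorname{tr}N_0^2}{r(r+2)},\qquad\text{while}\qquad m|N|^2\ge\frac{s^2}r+\frac{s^2}i+\operatorname{tr}N_0^2 .$$
Since $m=r+i$ and $i\ge2$, we have $2/(r+2)\le i/m$. So we may take $\gamma_3=i/r$.

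The claim and (3.5) also show that $\|A'\|\le\operatorname{tr}A'/r$, and likewise for $A$. Hence
$$i\sigma_i(A)\ge\sigma_{i-1}(A)\big(\sigma_1(A)-(i-1)\|A\|\big)\ge\frac{r-i+1}{r}\,\sigma_1(A)\sigma_{i-1}(A).$$
By (3.3), we may take $\gamma_1=i/(r-i+1)$. By (3.3), (3.4) and $\sigma_{i-1}(A_x)\le\sigma_{i-1}(A)$,
$$\rho|H_0|\le\frac{m-1}{r-1}\cdot\frac{\sigma_1(A)\sigma_{i-1}(A)}{r\,\sigma_i(A)}\,|\widehat A| .$$
So we may take $\gamma_2=\gamma_1(m-1)/(r-1)$. Finally,
$$\gamma_1\gamma_3+\gamma_2=\frac{i}{r-i+1}\Big(\frac ir+1+\frac i{r-1}\Big)\le\frac12\Big(\frac25+1+\frac12\Big)<1 .$$
Proposition 7 completes the proof. ∎

## 4. Proof of Theorem 1(b)

Fix $\varepsilon>0$ and assume $d\ge n^{3/4+\varepsilon}$. Put
$$\beta=\frac dn,\qquad \delta=\frac{n^{3/2}}{d^2}\le n^{-2\varepsilon},\qquad\tau=\operatorname{tr}\Sigma\Sigma',\qquad\lambda=\max(\|\Sigma\|,\|\Sigma'\|).$$
Since $\operatorname{tr}\Sigma=d$, we have $n^{-1/4}\le\beta\le\lambda\le1$. All estimates below are for large $n$. They are uniform in $i$, in the pair $(\mu,\mu')$, and in deterministic unit vectors $\theta,\theta'$ and projections $Q$.

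An event holds *with overwhelming probability* (w.o.p.) if, for every $b$, it fails with probability at most $n^{-b}$ for large $n$. We write $\xi\prec\zeta$, or $\xi=O_\prec(\zeta)$, if for every $a>0$ we have $|\xi|\le n^a\zeta$ w.o.p. We use three facts, in which $\zeta\ge n^{-C}$ is deterministic.

- **(E)** If $\xi\prec\zeta$ and $\mathbb E|\xi|^{3/2}\le n^C$, then $\mathbb E|\xi|\prec\zeta$. This is Hölder's inequality.
- **(C)** Let $N$ be symmetric with $\|N\|\le1$, either deterministic or independent of the sample defining $R$. If $NY\cdot Y\prec\zeta$, then $\operatorname{tr}N(R-\Sigma)\prec\sqrt n\,\zeta$. This follows from (2.4), applied conditionally on $N$, and Markov's inequality.
- **(G)** If a vector $v$ and a projection $Q$ are functions of $(R,R')$, then $G\cdot v\prec|R'v|$ and $|QG|^2=\operatorname{tr}QR'+O_\prec(\sqrt{\operatorname{tr}QR'})$. These are standard Gaussian moment bounds.

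### Step 1. The two random subspaces overlap

Apply (2.5) twice and use Lemma 3:
$$\tau\ge\operatorname{tr}\Sigma_+\Sigma_+'-4\sqrt n=\operatorname{tr}\Sigma_+^2-4\sqrt n\ge\frac{(d-1)^2}n-4\sqrt n\ge\frac{d^2}{2n}.\tag{4.1}$$

Call a projection $Q$ *good* if $\operatorname{tr}Q\Sigma'\ge d^2/(4n)$. By (C) and (G), for deterministic $Q$ we have
$$|QG|^2=\operatorname{tr}Q\Sigma'+O_\prec(\sqrt n),\qquad |G|^2=d+O_\prec(\sqrt d).$$
Hence, for good $Q$ and $x\sim\mu$,
$$|Qx|^2\ge\beta/8\ \text{ w.o.p.},\qquad\text{and so}\qquad\int|Qx|\,d\mu\ge1/n .\tag{4.2}$$

By (C), $\operatorname{tr}R_1\Sigma'\ge\operatorname{tr}R\Sigma'=\tau+O_\prec(\sqrt n)$. So $R_1$ is good w.o.p. Given $X_2,\dots,X_i$, the vector $X_1$ has density $|R_1x|/\int|R_1y|\,d\mu(y)$ with respect to $\mu$. When $R_1$ is good, this density is at most $n$. Estimates that hold w.o.p. for $x\sim\mu$ therefore also hold conditionally for $X_1$.

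### Step 2. Concentration in every direction

Suppose that $\zeta\in[\lambda,1]$ and that $|R\theta|^2,|R'\theta|^2\prec\zeta$ uniformly in $\theta$. This is true for $\zeta=1$. By (G), $(x\cdot\theta)^2\prec\zeta/d$ for $x\sim\mu$. By Step 1,
$$(Y\cdot\theta)^2=\frac{(X_1\cdot R_1\theta)^2}{|R_1X_1|^2}\prec\frac{\zeta\,|R_1\theta|^2}{d\beta}=\frac{\delta\zeta}{\sqrt n}\,|R_1\theta|^2 .$$
In particular $|R_1\theta|^2=|R\theta|^2+(Y\cdot\theta)^2\prec\zeta$, and hence $(Y\cdot\theta)^2\prec\delta\zeta^2/\sqrt n$. By (C) with $N=\theta\otimes\theta$,
$$(R-\Sigma)\theta\cdot\theta\prec\delta\zeta^2 .$$
The same holds for $R'$. Thus $\zeta$ may be replaced by $\max(\lambda,\delta\zeta)$. After at most $\lceil1/(8\varepsilon)\rceil$ repetitions we reach $\zeta=\lambda$. By polarization,
$$|R\theta|^2\prec\lambda,\qquad (R-\Sigma)\theta\cdot\theta'\prec\delta\lambda^2,\tag{4.3}$$
and likewise for $R'$.

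Apply (4.3) first to $R'$, conditionally on $R$, and then to $R$. This gives
$$R'\theta\cdot R\theta=\Sigma'\theta\cdot\Sigma\theta+O_\prec(\delta\lambda^2)\prec\lambda^2,\qquad G\cdot R\theta\prec|R'R\theta|\prec\lambda .\tag{4.4}$$

By independence, $R'Y\cdot Y\prec\lambda$. Apply (C) to $R$ with $N=R'$, and then to $R'$ with $N=\Sigma$. We get $\operatorname{tr}RR'=\tau+O_\prec(\sqrt n\,\lambda)$. By (4.1), $\sqrt n/\tau\le2\delta$ and $\tau^{-1/2}\le2\delta\lambda$. So (G) and (E) give
$$|RG|=\sqrt\tau\,(1+O_\prec(\delta\lambda)),\qquad \mathbb E|RG|=\sqrt\tau\,(1+O_\prec(\delta\lambda)).\tag{4.5}$$

### Step 3. Isotropy

Insert (4.3)–(4.5) into (2.2), and use $\Sigma_+=\Sigma_+'$. We obtain
$$\|\Sigma-\Sigma_+\|+\|\Sigma'-\Sigma_+\|\prec\delta\lambda^2 .\tag{4.6}$$

We now evaluate (2.3). The event $\operatorname{tr}RR'\ge3$ holds w.o.p. Its complement is negligible in (2.3), because the integrand is bounded by $|G|$. On this event, $R'RR'$ has at least three eigenvalues that are at least $1/n$. Hence $\mathbb E[|RG|^{-2}\mid R,R']\le n$, and we may integrate by parts in the Gaussian variable:
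$$\mathbb E\Big[\frac{(G\cdot\theta)(G\cdot R\theta)}{|RG|}\,\Big|\,R,R'\Big]
=\mathbb E\Big[\frac{R'\theta\cdot R\theta}{|RG|}-\frac{(G\cdot R\theta)(G\cdot RR'\theta)}{|RG|^3}\,\Big|\,R,R'\Big].$$
Both terms on the right are bounded by $|RG|^{-1}$, so (E) applies to them.

By (4.4) and (4.5), the first term equals $\tau^{-1/2}\big(R'\theta\cdot R\theta+O_\prec(\delta\lambda^3)\big)$. The second is $O_\prec(\lambda\tau^{-3/2})$, and
$$\lambda/\tau\le2\delta\lambda/\sqrt n\le2\delta\lambda^3.$$
By independence, $\mathbb E[R'\theta\cdot R\theta]=\Sigma'\theta\cdot\Sigma\theta$. Thus (2.3) becomes
$$\frac\tau{i+1}\,(1-\Sigma_+\theta\cdot\theta)=\Sigma'\theta\cdot\Sigma\theta+O_\prec(\delta\lambda^3).$$

Take $\theta$ to be an eigenvector of $\Sigma_+$. By (4.6), every eigenvalue $s\ge0$ of $\Sigma_+$ satisfies
$$s^2+\frac{\tau}{i+1}\,s=\frac\tau{i+1}+O_\prec(\delta\lambda^3).$$
Subtracting the equations for the extreme eigenvalues gives $s_{\max}^2-s_{\min}^2\prec\delta\lambda^3$. By (4.6), $s_{\max}=(1+o(1))\lambda$, so $s_{\max}-s_{\min}\prec\delta\lambda^2$.

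Hence $\Sigma$ and $\Sigma'$ are within $O_\prec(\delta\lambda^2)$ of scalar matrices. Both have trace $d$, so $\lambda=(1+o(1))\beta$. Together with (4.3), this gives
$$\|\Sigma-\beta I\|\prec\delta\beta^2,\qquad R\theta\cdot\theta'=\beta\big(\theta\cdot\theta'+O_\prec(\delta\beta)\big),\tag{4.7}$$
and likewise for the primed objects.

### Step 4. Regularity

Estimate (4.7) allows rare events on which $|Rx|$ is tiny or zero, and these could dominate (2.9). We control them by using the fixed point equation again, through Lemma 5.

By (4.7), every projection of rank at least $r$ is good, for both $\Sigma$ and $\Sigma'$. Let $\omega(s)$ be the supremum of $\nu\{|Qy|\le s\}$ over these projections and over $\nu\in\{\mu,\mu'\}$. By (4.2) and (2.8),
$$w\ge1/n,\qquad\omega(1/n)\le n^{-10},\qquad\omega(s)\le\big(n^4sM(s)\big)^2 .$$
The function $M$ is non-increasing. Hence, for $0<t<1/n$,
$$M(t)\le n+\int_t^{1/n}\frac{\omega(s)}{s^2}\,ds\le n+\int_0^\infty\min\Big(\frac{n^{-10}}{s^2},\,n^8M(t)^2\Big)ds=n+\frac2nM(t).$$
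Since $M(t)$ is finite, $M(t)\le2n$ for all $t$. Therefore $\omega(s)\le4n^{10}s^2$, which gives $M_*\le n^C$ for an absolute constant $C$. So Lemma 6 applies. By (2.7), after increasing $C$,
$$\sup_{x\in S}\mathbb E|Rx|^{-3/2}\le n^C .\tag{4.8}$$

### Step 5. Conclusion

Let $x,v$ be orthonormal. By (4.7),
$$\frac{|Rv|^2}{|Rx|}-\frac{(Rx\cdot v)^2}{|Rx|^3}=\sqrt\beta\,\big(1+O_\prec(\delta\beta)\big).$$
The left side lies in $[0,|Rx|^{-1}]$. By (2.9), (4.8) and (E),
$$A'(x)v\cdot v=c_d\sqrt\beta\,\big(1+O(n^{-\varepsilon}\beta)\big)$$
uniformly in $x$ and $v$. The same holds for $A$. For $n\ge n_0(\varepsilon)$, the operators $A$ and $A'$ are therefore positive definite with eigenvalue ratios at most $1+\beta/16$, and $d\ge14$. By Proposition 8, $K$ is a ball. ∎

## 5. Proof of Theorem 2

In this section, positive constants $c,C$ may depend on $n$. We first show that an upper bound on $\mathcal P_i$ prevents collapse to dimension $i$ or less.

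Let $L$ be a convex body. By John's theorem, after a rigid motion we have $P\subset L\subset n^{3/2}P$ for a centred coordinate box $P$ with sides $\ell_1\ge\dots\ge\ell_n$. Put $v=\ell_1\cdots\ell_{i+1}$, so that $V_{i+1}(L)\le Cv$.

For an $i$-element set $J$ and $j\notin J$, consider the section of $P$ by $\operatorname{span}\{e_l:l\in J\}$. Monotonicity of $V_i$ gives
$$h_{\Pi_iL}(x)\ge|x_j|\prod_{l\in J}\ell_l .$$
So $\Pi_iL$ contains the points $\pm(v/\ell_j)e_j$ for $2\le j\le i+1$. Since $i+2\le n$, it also contains $\pm(v/\ell_{i+1})e_{i+2}$. Hence $V_{i+1}(\Pi_iL)\ge c\,v^i\ell_1/\ell_{i+1}$, and
$$\mathcal P_i(L)\ge c\,\ell_1/\ell_{i+1}.\tag{5.1}$$

Let $K_k$, $k\ge1$, be the normalized iterates. They are origin-symmetric and uniformly bounded. By (1.1), $\mathcal P_i(K_k)$ is non-increasing, so it converges. By (5.1) and the normalization, $V_{i+1}(K_k)$ is bounded away from zero.

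Let $L$ be the limit of a subsequence $K_{k_j}$. Passing to a further subsequence, $K_{k_j-1}$ converges to a set $L_0$ of dimension at least $i+1$. Every hyperplane projection of $L_0$ has dimension at least $i$. So $\Pi_iL_0$ has non-empty interior, and by continuity $L$ is a dilate of it. Continuity also gives
$$\mathcal P_i(L)=\lim_k\mathcal P_i(K_k)=\mathcal P_i(\Pi_iL).$$
By (1.1), $L$ is a solution, and by Theorem 1 it is the unit ball. By the Blaschke selection theorem, the whole sequence converges to the unit ball. ∎
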